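# Fourier Phase Retrieval without Masks or Anchors: Fundamental Limits and Efficient Algorithms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guarantees for efficient and stable phase retrieval, including the sharp ones known for PhaseMax, rely on random or specially designed measurements. This paper treats the classical problem, in which only the magnitudes of one oversampled two-dimensional Fourier transform are observed. We prove that a complex Gaussian image with $n$ pixels can be recovered with vanishing error from $\mathrm{polylog}(n)$ photons per pixel, in $n\,\mathrm{polylog}(n)$ operations. Both bounds are optimal up to logarithmic factors. We also prove that every image, after a Gaussian perturbation of inverse polynomial size, can be recovered in polynomial time with polynomial sensitivity to arbitrary errors. For noiseless data, the resulting estimate is an anchor from which PhaseMax recovers the image exactly.

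## I. Introduction

### A. Background

Phase retrieval asks for an $n$-dimensional vector $\xi$ given $m$ magnitudes $y_i=|\langle a_i,\xi\rangle|$. The PhaseMax method [2], [3] solves the convex program

$$\max_x\ \operatorname{Re}\langle x_{\rm init},x\rangle\quad\text{s.t.}\quad|\langle a_i,x\rangle|\le y_i,\quad 1\le i\le m,\tag{1}$$

where the anchor $x_{\rm init}$ has cosine similarity $\rho_{\rm init}$ with $\xi$. For real Gaussian sensing vectors, Dhifallah, Thrampoulidis and Lu [1] determined exactly which pairs $(m/n,\rho_{\rm init})$ lead to recovery, and gave an iteration that needs a weaker anchor. In that model, message passing is now known to succeed from a random start once $m/n$ exceeds about $1.13$ [4]. There are also guarantees for Fourier measurements taken through several random masks [5], [6].

These models stand in for the problem met in diffraction imaging [7], [8], which offers no random sensing vectors, masks or anchor. The unknown is an $N\times N$ complex image $\xi$. We put $n=N^2$ and index the pixels by $k\in\{-\frac{N-1}2,\dots,\frac{N-1}2\}^2$. Define

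$$F_x(p)=\frac1N\sum_k x_k\,e^{2\pi i\,k\cdot p/N},\qquad p=(z_1,z_2)\in\mathbb C^2,$$

and write $F=F_\xi$. One observes noisy values of $|F(t)|$ on the grid $\Omega=\frac NM\{0,\dots,M-1\}^2$, so $m=M^2$. The data are unchanged by a global phase and by passing to the twin image $\xi^*_k=\overline{\xi_{-k}}$. We therefore measure error by

$$\mathrm{NMSE}_n=\min_{|c|=1}\ \min\{\|\hat x-c\xi\|^2,\|\hat x-c\xi^*\|^2\}\,/\,\|\xi\|^2 .$$

A generic image is determined by exact data, because a generic polynomial in two variables is irreducible [9], [10]. Exact data can be inverted by polynomial factorization [11], but an arbitrarily small perturbation destroys the factorization. Smooth images can also be extremely ill-conditioned [12]. Efficient methods with noise analyses exist when a known reference or a dominant impulse is added to the signal [13], [14]. Noise thresholds for the unmodified problem are studied in [15]. To our knowledge, no polynomial-time algorithm has been proved to solve it for typical images even under inverse polynomial noise.

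### B. Contributions

*1. Recovery from few photons in nearly linear time.* We move the randomness from the sensing vectors to the image. For a Gaussian image and any oversampling ratio $\alpha>4$, Theorem 1 gives

$$\mathrm{NMSE}_n\to0\quad\text{with }(\log n)^C\text{ photons per pixel and }n(\log n)^C\text{ operations.}$$

Theorem 2 shows that no estimator succeeds with $o(1)$ photons per pixel. It also shows that randomness of the noise is essential: adversarial errors of size about $n^{-1/4}$ already prevent recovery.

*2. From random images to arbitrary images.* Theorem 3 shows that the problem has polynomial complexity and a polynomial condition number in the smoothed sense of Spielman and Teng [16]. It also gives an exact recovery guarantee for PhaseMax with plain Fourier measurements, using an anchor computed from the data.

The starting point of our algorithm is the zero-sheet method of Lane, Fright and Bates [17] and of Izraelevitz and Lim [18]; see also [19]. That method separates the factors of the Fourier intensity by following their complex zero sets. Our main step is to prove that the separation can be done *locally*, with polynomial precision. The proof adapts the monodromy argument for Lefschetz pencils [20]. We then join the local estimates by least squares, as in wavefront reconstruction [21], and the joining problem is a form of synchronization on a grid [22]. The local errors here are dependent, so this step also needs a decorrelation inequality.

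## II. Performance Analysis for Random Images

### A. Technical Assumptions

- **(A.1)** The pixels of $\xi$ are independent standard complex Gaussians, so $\mathbb E|F(t)|^2=1$ for real $t$.
- **(A.2)** $m/n\to\alpha\in(4,\infty)$ as $n\to\infty$.
- **(A.3)** Given $\xi$, the observations are independent Poisson counts with means $\lambda|F(t)|^2$, $t\in\Omega$, where $\lambda$ is known.

Running times count arithmetic operations, comparisons, evaluations of elementary functions and draws of scalar random variables.

### B. Fundamental Limits of Fourier Phase Retrieval

**Theorem 1 (Recovery from few photons).** *Assume (A.1)–(A.3). For every $a\ge1$ there are a constant $C=C(a,\alpha)$ and an algorithm using $O(n(\log n)^C)$ operations such that, whenever $\lambda\ge(\log n)^C$,*

$$\mathbb P\big(\mathrm{NMSE}_n\le(\log n)^{-a}\big)\longrightarrow1 .$$

*The same holds for the data $y_t=|F(t)+\lambda^{-1/2}w_t|$, with independent standard complex Gaussians $w_t$.*

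**Theorem 2 (Converse).** *Assume (A.1) and (A.2), and consider any estimator.*

*(a) Under (A.3),*

$$\mathbb P(\mathrm{NMSE}_n\le1/2)\le\frac{m\lambda+\log2}{(n-2)\log2}.$$

*(b) Suppose instead that an adversary may alter each $|F(t)|$ by at most $2\sqrt{(\log m)/N}$. Then some adversary forces $\mathbb P(\mathrm{NMSE}_n>1/4)\ge1/2-o(1)$.*

All proofs are in the appendix.

## III. The Algorithm and Arbitrary Images

### A. PhaseSheet: Separating Zeros Locally

Let $F^*(p)=\overline{F(\bar p)}$, the transform of the twin image. The entire function $P=FF^*$ equals $|F|^2$ on $\mathbb R^2$.

By a *line* we mean a complex line $\{z_1=j\}$ or $\{z_2=j\}$ with $j\in\mathbb Z$. In our models, the restriction $f$ of $F$ to a line almost surely has no real zeros and has the form

$$f(z)=c\prod_{l=1}^{N-1}\sin\frac{\pi(z-\rho_l)}N .\tag{2}$$

The partial fraction expansion of the cotangent gives, for real $s$,

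$$\frac{d}{ds}\arg f(s)=\sum_{\rho:\,f(\rho)=0}\frac{\operatorname{Im}\rho}{|s-\rho|^2}.\tag{3}$$

So the phase is known once we decide which zeros of $P$ belong to $F$. The algorithm, which we call PhaseSheet, has four steps.

1. **Interpolation.** Build a holomorphic approximation $\tilde P$ of $P$ on a ball in $\mathbb C^2$.
2. **Separation.** On a fine grid, mark the points where $\tilde P$ is small and its gradient is not. Sort the zeros of $\tilde P$ on the lines by the connected components of the marked set.
3. **Phase estimation.** Insert one class of zeros into (2) or (3).
4. **Gluing.** Reconcile the global phases and twin choices of different balls.

For Theorem 1 the balls have polylogarithmic radius. For the next theorem one large ball is used, and Step 4 is not needed.

### B. Performance Guarantees for Arbitrary Images

**Theorem 3 (Smoothed complexity and exact recovery).** *There are absolute constants $C,N_0$ with the following property. Let $N\ge N_0$, $M\ge2N-1$, $\sigma,\eta\in(0,1]$ and $B=(N/(\sigma\eta))^C$. Let $\xi=\xi_0+\sigma g$, where $\xi_0$ is any image with $\|\xi_0\|\le N$ and $g$ has independent standard complex Gaussian pixels. With probability at least $1-\eta$, both statements below hold.*

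*(a) For every $0<\varepsilon\le1/B$ and all data with $|y_t-|F(t)||\le\varepsilon$, PhaseSheet, given $\sigma,\eta,\varepsilon$, achieves $\mathrm{NMSE}_n\le(B\varepsilon)^2$ in $O(Bm\log(1/\varepsilon))$ operations.*

*(b) For noiseless data and every anchor with $\rho_{\rm init}^2\ge1-1/B$, the program (1) returns $\xi$ up to a global phase. The same is true with $\xi^*$ in place of $\xi$.*

In particular, for noiseless data, PhaseSheet with $\varepsilon=B^{-2}$ followed by one PhaseMax step recovers the image exactly, up to the trivial ambiguities.

## IV. Conclusion

Two-dimensional Fourier phase retrieval is tractable for typical images without any modification of the measurements. Gaussian images can be recovered with nearly optimal photon count and running time, and slightly perturbed arbitrary images can be recovered stably in polynomial time.

The results concern complex images with a known square support. The exponents are large and unoptimized, and we make no claim of practical efficiency. Whether a constant number of photons per pixel suffices remains open.

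## Appendix

### A. Notation and Cited Results

Let $B_r$ be the open Euclidean ball of radius $r$ about $0$ in $\mathbb C^2$, and put

$$\omega(p)=\exp(\pi|\operatorname{Im}z_1|+\pi|\operatorname{Im}z_2|).$$

Then $|F_x|\le\|x\|\,\omega$. Since $\log\omega$ is Lipschitz, Cauchy's estimates turn bounds relative to $\omega$ into similar bounds on derivatives. Shifting a coordinate by $N$ multiplies $F_x$ by $(-1)^{N-1}$. Parseval's identity gives

$$\sum_{t\in\{0,\dots,N-1\}^2}|F_x(t)|^2=\|x\|^2,\qquad\sum_{t\in\Omega}|F_x(t)|^2=\frac mn\|x\|^2.\tag{4}$$

The constant $C$ may change from line to line. It is absolute in Appendices B–E, and may depend on the fixed parameters in Appendices F and G.

Besides textbook analysis, we use three known results.

- **Edelman–Kostlan formula** [23, §2.4]. The zeros of a centered complex Gaussian entire function $f$ have mean density $\frac1{4\pi}\Delta\log\mathbb E|f(z)|^2$.
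- **Geometric Brascamp–Lieb inequality** [24]. Let $g$ be a standard Gaussian vector, and let $\Pi_v$ be orthogonal projections with $\sum_v\Pi_v\preceq KI$. For functions $f_v\ge0$,
$$\mathbb E\prod_vf_v(\Pi_vg)^{1/K}\le\prod_v\big(\mathbb Ef_v(\Pi_vg)\big)^{1/K}.$$
This follows from the usual form, in which the weighted projections sum to $I$, by adding rank-one projections carrying constant functions.
- **Resistance of a grid** [25, Ch. 9]. In a square grid graph of side at most $N$, the effective resistance between two vertices is at most $C\log N$.

**Definition.** Let $h\ge2$ be an integer, $R=100h$ and $\kappa\ge2$. An entire function $F$ is *$(h,\kappa)$-regular* if:

- **(R1)** $|F|\le\kappa\omega$ and $|F|+|\nabla F|\ge\omega/\kappa$ on $B_{2R}$.
- **(R2)** $|F|+|F^*|+|\det(\nabla F,\nabla F^*)|/\omega\ge\omega/\kappa$ on $B_{2R}$.
- **(R3)** On each line with $|j|\le h$, the restriction $f$ satisfies $|f|+|f'|\ge\omega/\kappa$ and $|f|+|f^*|\ge\omega/\kappa$ for $|z|\le2h$, and $|f|\ge\omega/\kappa$ for $|z|=h$.

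If $F$ is regular, so is $F^*$.

### B. Local Connectedness of the Zero Set

The following deterministic lemma is a local version of irreducibility.

**Lemma 1.** *Suppose that (R1) holds and $h\ge\log\kappa$. Then all zeros of $F$ in $B_{2h}$ lie in one connected component of $\mathcal Z=\{F=0\}\cap B_R$.*

*Proof.* By (R1), $\mathcal Z$ is a smooth complex curve. Let

$$G(p)=\exp\big(R/8-(z_1^2+z_2^2)/R\big).$$

Since $2|\operatorname{Im}z_i|^2/R\le\pi|\operatorname{Im}z_i|$ on $B_R$, we have there

$$\frac R8-\frac{|p|^2}R-\sqrt2\pi|p|\ \le\ \log\frac{|G|}{\omega}\ \le\ \frac R8-\frac{|p|^2}R .$$

Thus $|G|\ge e^{R/30}\omega>|F|$ on $B_{2h}=B_{R/50}$. On the shell $R/2\le|p|<R$ we have $|G|\le e^{-R/8}\omega$. Also $|\nabla G|\le2|G|$ on $B_R$.

Choose a smooth cutoff $0\le\beta\le1$, compactly supported in $B_R$, equal to $1$ near $\overline B_{R/2}$, with $|\nabla\beta|\le1$. For $|\zeta|\le1$, consider $F-\zeta\beta G$.

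At a zero of this function in the shell, (R1) gives $|\nabla F|\ge(1/\kappa-e^{-R/8})\omega$. The differential of $\zeta\beta G$ has norm at most $3e^{-R/8}\omega$, which is smaller. So the real differential of $F-\zeta\beta G$ is onto at such a zero.

The same holds at zeros in $\overline B_{R/2}$, unless $\zeta$ lies in the set $\Sigma$ of critical values of $U=F/G$ on that closed ball. The set $\Sigma$ is finite, because a holomorphic function has finitely many critical values on a compact set. By (R1), $0\notin\Sigma$.

Let $p_0,p_1\in B_{2h}$ be zeros of $F$. The set $B_{2h}\setminus U^{-1}(\Sigma)$ is connected, being the complement of a proper analytic subset. Join $p_0$ to $p_1$ in it by a smooth path $p_s$, $0\le s\le1$, and put

$$H_s=F-U(p_s)\,\beta G .$$

Then $H_0=H_1=F$, $H_s(p_s)=0$, and $dH_s$ is onto at every zero of $H_s$ in $B_R$.

Near $\{(s,p):H_s(p)=0\}$, let $V_s$ be the least-norm solution of $dH_s(V_s)=-\partial_sH_s$. Extend it to $[0,1]\times B_R$ using a smooth cutoff. This field vanishes outside $\operatorname{supp}\beta$. Its flow $\Phi_s$ therefore exists, fixes all points outside $\operatorname{supp}\beta$, and maps $\mathcal Z$ onto $\{H_s=0\}$.

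Now $s\mapsto\Phi_s^{-1}(p_s)$ is a path in $\mathcal Z$ from $p_0$ to $\Phi_1^{-1}(p_1)$. Every component of $\mathcal Z$ leaves $\operatorname{supp}\beta$, since $\mathbb C^2$ contains no compact complex curve. Hence $\Phi_1$ maps each component to itself, and $\Phi_1^{-1}(p_1)$ lies in the component of $p_1$. ∎

### C. Regularity of Random Images

**Lemma 2.** *Let $N\ge20$, $0<\sigma\le1$, $F=F_{\xi_0+\sigma g}$ and $\Lambda\ge\max\{R,e^{R/N},1/\sigma,\|\xi_0\|\}$. Then $F$ is $(h,\Lambda^C)$-regular with probability at least $1-1/\Lambda$.*

*Proof.* **Upper bounds.** We have $\mathbb E|F_g|^2\le\omega^2$. Apply Markov's inequality to $\int_{B_{3R}}|F_g|^2/\omega^2$, then the mean value inequality and Cauchy's estimates. With probability at least $1-\Lambda^{-2}$, the function $F$ and its derivatives of order at most two are bounded by $\Lambda^C\omega$ on $B_{2R}$. Call this event $\mathcal U$. On $\mathcal U$, the left sides in (R1)–(R3), divided by $\omega$, are $\Lambda^C$-Lipschitz.

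**Nondegeneracy.** Write $\mathcal J(p)=(F,\nabla F)(p)/\omega(p)\in\mathbb C^3$. We claim that for $p\in B_{2R}$ and $0<\theta\le1$,

$$\operatorname{Cov}\mathcal J(p)\succeq\Lambda^{-C}I,\qquad\operatorname{Cov}\big(\mathcal J(p),\mathcal J(\bar p)\big)\succeq(\theta/\Lambda)^CI\ \text{ if }|\operatorname{Im}p|\ge\theta.\tag{5}$$

It suffices to realize each unit vector of jets by an image of norm at most $\Lambda^C$, respectively $(\Lambda/\theta)^C$.

Put $q=\lceil N/R\rceil$ and $\zeta_i=e^{2\pi\sqrt{-1}\,qz_i/N}$. On $B_{2R}$, both $|\zeta_i|$ and $|d\zeta_i/dz_i|$ lie between $\Lambda^{-C}$ and $\Lambda^C$. Define

$$b(p')=N^{-2}\sum_{k:\ k_1,k_2\le\frac{N-1}2-3q}e^{2\pi i\,k\cdot(p'-\operatorname{Re}p)/N}.$$

All terms are positive at $p'=p$. Keeping the $q^2$ terms nearest the appropriate corner gives $b(p)\ge\Lambda^{-C}\omega(p)$. Also $|\nabla b(p)|\le C\omega(p)$.

If $Q$ is a polynomial of degree at most three, then $b\,Q(\zeta_1,\zeta_2)$ is the transform of an image whose norm is at most the sum of the moduli of the coefficients of $Q$. Affine $Q$ with coefficients at most $\Lambda^C$ realize every unit jet at $p$. This proves the first bound.

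For the second, choose $i$ with $|\operatorname{Im}z_i|\ge\theta/2$, and include the factor $(\zeta_i-\zeta_i(\bar p))^2$ in $Q$. It annihilates the jet at $\bar p$ and has modulus at least $(\theta/\Lambda)^C$ at $p$. Exchanging $p$ and $\bar p$ and adding the two constructions proves (5).

**Nets.** Let $\Psi\ge0$ be one of the normalized left sides, restricted to a subset of $B_{2R}$ lying in a $d$-dimensional real affine space, or to a circle with $d=1$. Suppose that at each point

$$\mathbb P(\{\Psi\le s\}\cap\mathcal U)\le\Lambda^Cs^{e}\quad(0<s\le1),\qquad e\ge d+1.$$

A net with $\Lambda^Cs^{-d}$ points gives $\mathbb P(\{\inf\Psi\le s/2\}\cap\mathcal U)\le\Lambda^Cs$. This is at most $\Lambda^{-3}$ when $s$ is a suitable negative power of $\Lambda$.

The density bounds implied by (5) give the following exponents.

| Condition | Domain | $d$ | $e$ |
|---|---|---|---|
| Lower bound in (R1) | $B_{2R}$ | 4 | 6 |
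| (R2) | real points | 2 | 3 |
| (R2) | $\lvert\operatorname{Im}p\rvert\ge\theta$ | 4 | 5 |
| $\lvert f\rvert+\lvert f'\rvert$ | disc | 2 | 4 |
| $\lvert f\rvert+\lvert f^*\rvert$ | real points | 1 | 2 |
| $\lvert f\rvert+\lvert f^*\rvert$ | $\lvert\operatorname{Im}z\rvert\ge\theta$ | 2 | 4 |
| $\lvert f\rvert$ | circle | 1 | 2 |

Each small complex coordinate of a jet contributes $s^2$. The determinant contributes at least one more factor $s$. Indeed, within a ball of radius $\Lambda^C$, the sets $\{|\operatorname{Im}(u_1\bar u_2)|\le s\}$ and $\{|u_1u_4-u_2u_3|\le s\}$ have volume at most $\Lambda^Cs$, because $1/|u_1|$ is locally integrable on $\mathbb C$.

Treat the real points first. By the Lipschitz bound, the resulting estimates extend to $|\operatorname{Im}p|\le\theta$ for some $\theta=\Lambda^{-C}$. Use this $\theta$ in the remaining cases. Counting all lines, there are at most $\Lambda$ applications of the net argument, so a union bound finishes the proof. ∎

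### D. Analysis of the Separation Step

**Proposition 1.** *Let $F$ be $(h,\kappa)$-regular, with $\log\kappa\le h\le\kappa$. Let $\tilde P$ be holomorphic and satisfy $|\tilde P-P|\le\delta\omega^2$ on $B_{2R}$, where $\delta\le\kappa^{-C}$. Using $\kappa^C\log(1/\delta)$ operations and evaluations of $\tilde P,\nabla\tilde P$, one can compute the zeros in $|z|<h$ of one of $F,F^*$ on all lines with $|j|\le h$, to accuracy $\kappa^C\delta$. The choice between $F$ and $F^*$ is the same on all lines.*

*These zeros satisfy $|\operatorname{Im}\rho|\ge\kappa^{-C}$, and each is at distance at least $\kappa^{-C}$ from all other zeros of $P$ on its line.*

*Proof.* Let $\tau=\kappa^{-C_1}$, with $C_1$ large compared with the other constants in this proof, and assume $\delta\le\tau^5$.

**Zeros on a line.** If $ff^*$ is small relative to $\omega^2$, then by (R3) exactly one factor is small, and the derivative of that factor is not. Hence

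$$|ff^*|+|(ff^*)'|\ge\kappa^{-C}\omega^2\qquad(|z|\le2h).$$

Together with the derivative bounds, this shows that the zeros of $P$ are simple and $\kappa^{-C}$-separated. By (R3), they are at distance at least $\kappa^{-C}$ from the real axis and from the circle $|z|=h$.

Rouché's theorem matches the zeros of $\tilde P$ in the disc with those of $P$, at distance at most $\kappa^C\delta$. To find them, run Newton's method from all points of a grid of mesh $\tau^4$ at which $|\tilde P|\le\tau^3\omega^2$, and remove duplicates. The bounds above ensure quadratic convergence from these points.

**The graph.** In a cubic grid of mesh $\tau^4$ in $B_{R+2}$, mark the points where

$$|\tilde P|\le\tau^3\omega^2,\qquad|\nabla\tilde P|\ge\tau\omega^2 .$$

Join marked points at distance at most $4\tau^4$. Attach each computed zero to its nearest grid point. Output the zeros attached to the same component as the first one.

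Put $\mathsf a=|F|/\omega$ and $\mathsf b=|F^*|/\omega$. At a marked point, $\mathsf a\mathsf b\le2\tau^3$. Since $\nabla P=F^*\nabla F+F\nabla F^*$, it follows that

$$\max(\mathsf a,\mathsf b)\ge\kappa^{-C}\tau,\qquad\min(\mathsf a,\mathsf b)\le\kappa^C\tau^2 .$$

Both functions are $\kappa^C$-Lipschitz, so the sign of $\mathsf a-\mathsf b$ is constant on each component of the graph.

Conversely, let $p\in B_{R+1}$ satisfy $F(p)=0$ and $\mathsf b(p)\ge\sqrt\tau$. By (R1), all grid points within $2\tau^4$ of $p$ are marked and have $\mathsf a<\mathsf b$. By (R3), this covers the zeros of $F$ on the lines. The symmetric statement holds for $F^*$, so zeros of $F$ and $F^*$ are never attached to the same component.

**All zeros of one factor are joined.** Take two of the zeros of $F$ on the lines. They lie in $B_{2h}$, so Lemma 1 joins them by a path in $\mathcal Z$. We reroute it so that $\mathsf b\ge\sqrt\tau$ throughout.

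At a point of $\mathcal Z$ with $\mathsf b<\sqrt\tau$, (R2) and the quantitative inverse function theorem make $(F,F^*)$ a coordinate system on a ball of radius $\kappa^{-C}$. After division by the value of $\omega$ at the center, this map and its inverse are $\kappa^C$-Lipschitz. So the point is within $\kappa^C\sqrt\tau$ of a common zero $p_0$ of $F$ and $F^*$. It lies in the coordinate disc

$$D(p_0)=\{F=0,\ |F^*|\le2\sqrt\tau\,\omega(p_0)\}$$

near $p_0$.

The same coordinates show that the common zeros are $\kappa^{-C}$-separated. The finitely many discs are therefore disjoint. They lie in $B_{R+1}$, miss the endpoints of the path, and have $\mathsf b\ge\sqrt\tau$ on their boundary circles.

For each disc in turn, replace the part of the path between its first entry and last exit by a boundary arc. The grid points nearest the new path form a path in the graph. The same argument applies to $F^*$. ∎

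### E. Proof of Theorem 3

Let $\Lambda_0=N/(\sigma\eta)$ and $h=\lceil N\log\Lambda_0\rceil$. Apply Lemma 2 with $\Lambda=\Lambda_0^{101}$. With probability at least $1-\eta/2$, the function $F$ is $(h,\kappa)$-regular for some deterministic $\kappa=\Lambda_0^C$. For $N\ge N_0$, we have $\log\kappa\le h\le\kappa$.

On each line, $f$ is an exponential factor times a polynomial in $e^{2\pi iz/N}$. Its two extreme coefficients are complex Gaussians of variance $\sigma^2/N$. With probability at least $1-\eta/2$, we have $\|\xi\|\le3N/\sqrt\eta$, and these coefficients exceed $\sigma\sqrt\eta/(4N)$ in modulus on all lines.

Cauchy's root bound then gives $|e^{2\pi i\rho/N}|^{\pm1}\le\Lambda_0^3$ for every zero $\rho$. So each zero has a representative modulo $N$ in $|z|<h$. We work on the intersection of these two events.

**Part (a).** The function $P$ has frequency indices in $\{-(N-1),\dots,N-1\}^2$. Define $\tilde P$ by taking the discrete Fourier coefficients of $(y_t^2)$ at these indices. Since $M\ge2N-1$,

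$$\frac{|\tilde P-P|}{\omega^2}\le\frac{4N^2}m\sum_{t\in\Omega}\big|y_t^2-|F(t)|^2\big|\le\kappa^C\varepsilon.\tag{6}$$

Proposition 1 applies with $\delta=\kappa^C\varepsilon$. Suppose that it returns the zeros of $F$; the other case is symmetric. Their separation lets us identify repeated classes modulo $N$.

For real $s$, the logarithmic derivative of $\sin(\pi(s-\rho)/N)$ in $\rho$ is at most $C(1+1/|\operatorname{Im}\rho|)\le\kappa^C$. Hence (2) gives both ratios in

$$F(j,j')=F(0,0)\cdot\frac{F(j,0)}{F(0,0)}\cdot\frac{F(j,j')}{F(j,0)},\qquad0\le j,j'<N,\tag{7}$$

with relative error $\kappa^C\delta$. By (R3), $|F(0,0)|\ge1/(2\kappa)$, so $\tilde P(0)^{1/2}$ estimates this modulus with relative error $\kappa^C\delta$. Fourier inversion and (4) prove (a).

**Part (b).** Let $d$ be an image with $\operatorname{Im}\langle\xi,d\rangle=0$. For small real $s$, use the data $y_t=|F_{\xi+sd}(t)|$. The zeros of $\tilde P$ near those of $F$ are then exactly the zeros of $F_{\xi+sd}$. Formula (7), applied to these zeros, returns $\xi+sd$ up to a phase. Use the error bound just proved with the middle expression of (6) as $\delta$, divide by $|s|$, and let $s\to0$. This gives

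$$\|d\|\le\frac{\kappa^C}m\sum_{t\in\Omega}\big|\operatorname{Re}\big(\overline{F(t)}F_d(t)\big)\big|.\tag{8}$$

Now let $x$ be feasible in (1). Rotate it so that $\langle\xi,x\rangle\ge0$, and put $d=x-\xi$. Feasibility makes every $\operatorname{Re}(\overline{F(t)}F_d(t))$ nonpositive. By (4) and (8), $\langle\xi,d\rangle\le-\kappa^{-C}\|d\|$.

Up to a complex scalar, the anchor is $\xi+e$, with $e\perp\xi$ and $\|e\|\le\sqrt{2/B}\,\|\xi\|$. If the exponent in $B$ is large enough, then for $d\ne0$,

$$|\langle\xi+e,x\rangle|\le\|\xi\|^2-(\kappa^{-C}-\|e\|)\|d\|<\|\xi\|^2 .$$

The feasible set is invariant under global phases, so every maximizer is a phase multiple of $\xi$. The argument for $\xi^*$ is identical. ∎

### F. Decorrelation of Local Estimates

We now assume (A.1)–(A.3), with $N$ large. Set

$$h=\lceil(\log n)^{1000a}\rceil,\quad\gamma=10^{-3},\quad\ell=\lfloor h^{1-\gamma}\rfloor,\quad W=h^{1+\gamma},\quad J=\lfloor h^{0.04}\rfloor,\quad\varepsilon=h^{-A}.$$

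The large constant $A$ is fixed in Appendix G. Note that $\log N\le h^\gamma$. We assume $\lambda\ge\varepsilon^{-2}$.

If $c_t$ is the observed count, draw $\Gamma_t$ from the Gamma distribution with shape $c_t+1$ and scale $1$. By the Poisson mixture formula for the noncentral chi-square distribution, $\sqrt{\Gamma_t/\lambda}$ has the law of $|F(t)+\lambda^{-1/2}w_t|$ given $\xi$. Adding complex Gaussian noise to this number and taking the modulus raises the noise level to $\varepsilon$. So we may assume

$$y_t=|Z_t|,\qquad Z_t=F(t)+\varepsilon w_t\qquad(t\in\Omega).$$

For the analysis, also define $Z'_t=F(t)+\varepsilon w'_t$ on $\{0,\dots,N-1\}^2$, with fresh noise. Extend $Z$ and $Z'$ by the periodicity rule of $F$. The law of $(Z,Z')$ is invariant under complex conjugation, and conjugation does not change the data.

**Lemma 3.** *Let $1\le s\le L\le\sqrt N$. For $v\in s\mathbb Z^2\cap[0,2N)^2$, let $X_v$ be a bounded real function of the values of $(Z,Z')$ in the window $\|t-v\|_\infty\le L$. With $K=C(h^\gamma L/s)^2$,*

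$$\operatorname{Var}\sum_vX_v\le K\sum_v\operatorname{Var}X_v,\qquad\mathbb E\,e^{\sum_vX_v/K}\le\prod_v\big(\mathbb E\,e^{X_v}\big)^{1/K}.\tag{9}$$

*Proof.* Regard both families as indexed by the disjoint union of the two grids on the torus, and write both as $Z_t$. Let $Y_v=\sum_ta_v(t)Z_t$, with $a_v$ supported in window $v$. We first prove

$$\mathbb E\Big|\sum_vY_v\Big|^2\le K\sum_v\mathbb E|Y_v|^2.\tag{10}$$

For any coefficient vector $a$,

$$\mathbb E\Big|\sum_ta(t)Z_t\Big|^2=S(a)^2+\varepsilon^2\|a\|^2,\qquad S(a)=\sup_{\|x\|\le1}\Big|\sum_ta(t)F_x(t)\Big|.$$

Each point lies in at most $C(L/s)^2$ windows, which handles the noise term.

To bound $S(\sum_va_v)$, split a unit image $x$ into its four quadrants. By symmetry, it suffices to treat $x$ supported on $k_1,k_2\le0$. Put

$$q=\Big\lfloor\frac N{h^\gamma L}\Big\rfloor,\qquad D(z)=\frac1q\sum_{j=0}^{q-1}e^{2\pi ijz/N},\qquad\chi=1-(1-D)^b,$$

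and $\chi_v(t)=\chi(t_1-v_1)\chi(t_2-v_2)$. For real $|z|\le L$ we have $|1-D(z)|\le\pi h^{-\gamma}$. So a large constant $b$ makes $|1-\chi_v|\le\varepsilon$ on window $v$.

The frequency indices of $\chi_v$ lie in $[0,bq]^2$, and $bq<(N-1)/2$. Hence $\chi_vF_x=F_{x_v}$ for an image $x_v$. For real $z$,

$$|\chi(z)|\le2^b|D(z)|\le C\min\{1,\ h^\gamma L/\operatorname{dist}(z,N\mathbb Z)\}.$$

Thus $\sum_v|\chi_v|^2\le C(h^\gamma L/s)^2$ on $\mathbb R^2$. By (4), the same bound holds for $\sum_v\|x_v\|^2$. Finally,

$$\Big|\sum_v\sum_ta_v(t)F_x(t)\Big|\le\sum_vS(a_v)\|x_v\|+\varepsilon\sum_v\|a_v\|\,\|F_x\|_{\ell^2(\text{window }v)}.$$

Cauchy–Schwarz, (4) and the overlap bound give (10).

Let $\Pi_v$ project the underlying real Gaussian space onto the span of the real and imaginary parts of the variables in window $v$. By duality, (10) says that $\sum_v\Pi_v\preceq KI$. The second bound in (9) is now the Brascamp–Lieb inequality.

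For the first bound, conditional expectation given window $v$ acts on the $j$th Wiener chaos as $\Pi_v^{\otimes j}$. For $j\ge1$, we have $\Pi_v^{\otimes j}\preceq\Pi_v\otimes I$. So these conditional expectations sum to at most $KI$ on centered variables. This is the dual form of the variance bound. ∎

### G. Proof of Theorem 1

Let $u(t)=Z'_t/|Z'_t|$ for $t\in\mathbb Z^2$. Within one period these phases are independent and uniform, and

$$\mathbb E\big|u(t)-F(t)/|F(t)|\big|\le C\varepsilon .\tag{11}$$

The group $O(2)$ acts on complex fields by a global phase and possibly a conjugation. Write $\|\cdot\|_S$ for the root mean square over a finite set $S$, and define the pseudometric

$$d_S(u_1,u_2)=\min_{g\in O(2)}\|gu_1-u_2\|_S .$$

To *align* $u_1$ with $u_2$ on $S$ means to apply a minimizing $g$. This is computed from two inner products.

A *node* is a point $v\in\ell\mathbb Z^2\cap[0,2N)^2$. Its *tile* and its *patch* $Q_v$ consist of the integer points of $v+[0,\ell)^2$ and $v+[0,2\ell)^2$, respectively.

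#### 1) Local interpolation

By stationarity, consider the node $v=0$. For a large constant $b$, let

$$\phi(z)=\frac{\sin((2\pi+\frac1{2R})z)}{\pi z}\left(\frac{\sin(z/(2bR))}{z/(2bR)}\right)^b .$$

Its Fourier transform equals $1$ on $[-2\pi,2\pi]$ and vanishes outside $[-2\pi-1/R,\,2\pi+1/R]$. Since $M/N\to\sqrt\alpha>2$, Poisson summation gives

$$P(p)=\frac nm\sum_{t\in(N/M)\mathbb Z^2}|F(t)|^2\,\phi(z_1-t_1)\,\phi(z_2-t_2).$$

Define $\tilde P$ by keeping only $\|t\|_\infty\le W$ and replacing $|F(t)|^2$ by $y_t^2$. For $|\operatorname{Im}z|\le2R$,

$$|\phi(z)|\le Ce^{2\pi|\operatorname{Im}z|}\min\{1,(R/|z|)^b\}.$$

Therefore

$$\mathbb E\sup_{B_{2R}}\frac{|\tilde P-P|}{\omega^2}\le CW^2(\varepsilon+h^{-\gamma b}).\tag{12}$$

Lemma 2 with $\Lambda=R$ gives $(h,\kappa)$-regularity with probability at least $1-1/h$, where $\kappa$ is an absolute power of $h$. Take $\delta$ to be a sufficiently negative absolute power of $h$. Then choose $A$ and $b$ so that (12) is at most $\delta/h$. The hypotheses of Proposition 1 now hold on an event $\mathcal G$ of probability at least $1-2/h$.

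We stop the local procedure after its allotted $h^C$ operations. Whenever it does not produce an answer, it returns the constant field $1$.

#### 2) Local phases

Estimate phase increments along a line by keeping only $|\rho|<h$ in (3). For now, suppose that we use the exact zeros of $F$. On a segment $[s,s']\subset[0,h/2]$, the truncation error is at most $4|s'-s|\,T$, where

$$T=\sum_{|\rho|\ge h}\frac{|\operatorname{Im}\rho|}{|\rho|^2}.$$

With $y=\operatorname{Im}z$, we have

$$\mathbb E|f(z)|^2=\frac1N\sum_{k_1}e^{-4\pi k_1y/N}=\frac{\sinh(2\pi y)}{N\sinh(2\pi y/N)} .$$

The second derivative of the logarithm is at most $4\pi^2$, because it is the variance of a variable bounded by $2\pi$. The closed form shows that it is also at most $1/y^2$. So the zeros have mean density at most $C/(1+y^2)$. Integrating separately over $|y|\le h/2$ and $|y|>h/2$ gives

$$\mathbb ET\le C(\log h)/h.\tag{13}$$

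We improve on a single line by averaging over parallel lines. Put $r=\lfloor h^{2/3}\rfloor$. To compare the phases at $(0,0)$ and $(s,0)$, for an integer $0\le s<2\ell$, use the paths

$$(0,0)\to(0,j)\to(s,j)\to(s,0),\qquad1\le j\le r.$$

Let $\Theta_j$ be the estimated increment along path $j$, and let $U=r^{-1}\sum_je^{i\Theta_j}$.

By (13), the two short segments contribute an expected error of at most $Cr(\log h)/h$. Let $e_j$ be the error on the horizontal segment. The functions $F(\cdot,j)$ are independent and identically distributed, because the discrete Fourier transform is unitary. Hence so are the $e_j$.

Replacing $f$ by $f^*$ preserves its law and changes the sign of $e_j$. Thus $\nu=\mathbb Ee^{ie_j}$ is real, and $\nu\ge1-C\ell(\log h)/h\ge1/2$. If $U_0$ is the true ratio of the two phases, then

$$\mathbb E|U-\nu U_0|\le r^{-1/2}+Cr(\log h)/h\le Ch^{-1/3}\log h .$$

Moreover, $\big|U/|U|-U_0\big|\le4|U-\nu U_0|$.

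Use the transposed construction from $(s,0)$ to $(s,s')$, and multiply the two normalized averages. This defines a unit-modulus field $\hat u_0$ on $Q_0$.

On $\mathcal G$, the computed zeros give the increments $\pm\Theta_j+O(\kappa^C\delta)$, with one sign for all paths. Our choice of $\delta$ makes this error at most $1/h$. Together with (11), this gives $\mathbb E[d_{Q_0}(\hat u_0,u)^2\,\mathbf 1_{\mathcal G}]\le h^{-0.3}$.

Apply the same procedure at every node. Call $v$ *bad* if $d_{Q_v}(\hat u_v,u)>h^{-0.1}$. By Markov's inequality,

$$\mathbb P(v\text{ is bad})\le2h^{-0.1}.\tag{14}$$

This event depends only on $(Z,Z')$ within distance $W$ of $v$.

#### 3) Removing local failures

For $c\in J\ell\mathbb Z^2\cap[0,N)^2$, the *cell* $c$ is the square $c+[0,2J\ell)^2$. It contains $2J\times2J$ nodes. Let $X$ be the number of bad ones.

Lemma 3 applies with $K=Ch^{6\gamma}$. By (14),

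$$\mathbb Ee^{X/K}\le\exp(16J^2h^{-0.1})\le2 .$$

So $\mathbb P(X>3K\log N)\le2N^{-3}$. With probability $1-o(1)$, every cell therefore has at most $Ch^{0.007}$ bad nodes.

Call a tile *balanced* if the average of $u^2$ over it has modulus at most $1/2$. By Hoeffding's inequality, all tiles are balanced with probability $1-o(1)$. Let $\mathcal E$ be the intersection of these two events.

On a union $S$ of balanced tiles, $\|Lu\|_S\ge\|L\|/2$ for every real-linear map $L:\mathbb C\to\mathbb C$. The triangle inequality then shows that if $\|u_i-g_iu\|_S\le\theta$ for $i=1,2$, and $g$ aligns $u_1$ with $u_2$, then

$$\|gg_1-g_2\|\le8\theta.\tag{15}$$

For each row of nodes in a cell, form a candidate estimate as follows. Align the patches successively along that row, using their overlaps. Then align them up and down every column, starting from that row. On each tile, use the aligned estimate of its node.

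Suppose that $\mathcal E$ holds and that the row has no bad node. By (15), on all columns without bad nodes the candidate agrees with one common $gu$ to accuracy $CJh^{-0.1}$. The other columns form a fraction at most $Ch^{-0.033}$ of the cell. So the candidate is within distance $Ch^{-0.0165}$ of $u$.

Rows containing a bad node also form a fraction at most $Ch^{-0.033}$. Hence the average distance of the candidates from $u$ is at most $Ch^{-0.0165}$.

Let $\hat u_c$ be the candidate with the smallest average distance to all candidates. By the triangle inequality, its distance from $u$ is at most three times the preceding average. Thus, on $\mathcal E$,

$$d_{\text{cell }c}(\hat u_c,u)\le\theta:=h^{-0.016}\qquad\text{for every cell }c.\tag{16}$$

#### 4) Gluing the cells

Call a cell *sound* if its tiles are balanced and it satisfies the inequality in (16). For a sound cell, the alignment of $\hat u_c$ with $u$ is unique. Indeed, (15) fixes its determinant, and a nonzero inner product then fixes its angle. Denote the aligned field by $\tilde u_c$.

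For adjacent sound cells $c,c'$, put

$$e_{cc'}=\arg\sum_{t\in\text{overlap}}\tilde u_c(t)\overline{\tilde u_{c'}(t)} .$$

If either cell is not sound, put $e_{cc'}=0$. These variables have three properties:

- $|e_{cc'}|\le C\theta$ always.
- $e_{cc'}$ depends only on $(Z,Z')$ within distance $4J\ell$ of $c$.
- $\mathbb Ee_{cc'}=0$. Conjugating $(Z,Z')$ preserves the data and soundness, conjugates both aligned fields, and so changes the sign of $e_{cc'}$.

The algorithm first makes the twin choices consistent, by aligning neighboring cells along a spanning tree. On $\mathcal E$, (15) shows that afterwards either $\hat u_c=e^{i\vartheta_c}\tilde u_c$ for all $c$, or $\hat u_c=e^{i\vartheta_c}\overline{\tilde u_c}$ for all $c$, with unknown angles $\vartheta_c$. We treat the first case. The second only replaces $e$ by $-e$.

The algorithm measures the angles

$$\mathsf A_{cc'}=\arg\sum_{t\in\text{overlap}}\hat u_c(t)\overline{\hat u_{c'}(t)}\ \equiv\ \vartheta_c-\vartheta_{c'}+e_{cc'}\pmod{2\pi}.$$

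Choose real representatives arbitrarily on the bottom row and on all vertical edges of the grid of cells. Choose the others successively, so that the sum around each elementary square lies in $(-\pi,\pi]$.

Since $|e_{cc'}|\le C\theta$, these sums equal the corresponding sums of $e$. Thus $\mathsf A-e$ is a gradient. For suitable real representatives of the $\vartheta_c$,

$$\mathsf A_{cc'}=\vartheta_c-\vartheta_{c'}+e_{cc'} .$$

Let $\psi$ minimize $\sum_{cc'}(\mathsf A_{cc'}-\psi_c+\psi_{c'})^2$. The normal equations give

$$(\psi_c-\vartheta_c)-(\psi_0-\vartheta_0)=\sum_{\text{edges }\mathsf e}I^c_{\mathsf e}\,e_{\mathsf e},$$

where $I^c$ is the unit electrical current from $c$ to $0$. Its energy is the effective resistance, so $\sum_{\mathsf e}(I^c_{\mathsf e})^2\le C\log N$.

The right side is defined on the whole probability space and is centered. Apply Lemma 3 separately to horizontal and vertical edges, with $s=J\ell$ and $L=4J\ell$. This gives

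$$\mathbb E\Big(\sum_{\mathsf e}I^c_{\mathsf e}\,e_{\mathsf e}\Big)^2\le Ch^{2\gamma}\theta^2\log N\le Ch^{-0.029}.$$

Define $\hat u=e^{-i\psi_c}\hat u_c$ on $c+[0,J\ell)^2$. With $S=\{0,\dots,N-1\}^2$, the last bound and (16) yield

$$\mathbb E\big[d_S(\hat u,u)^2\,\mathbf 1_{\mathcal E}\big]\le Ch^{-0.029}.\tag{17}$$

#### 5) The final estimate

For $t\in S$, put $\hat F(t)=\max\{\tilde P(t),0\}^{1/2}\,\hat u(t)$, using the local interpolant of the tile containing $t$. Let $\hat x$ be the image with $F_{\hat x}=\hat F$ on $S$.

The squared error in the modulus is at most $|\tilde P(t)-P(t)|$, which is controlled by (12). For the phase error, use (11), (17), Cauchy–Schwarz and $\mathbb E|F(t)|^4=2$. We obtain

$$\mathbb E\big[d_S(\hat F,F)^2\,\mathbf 1_{\mathcal E}\big]\le Ch^{-0.014}.$$

By (4) and $\|\xi\|^2/n\to1$, we have $\mathrm{NMSE}_n\le h^{-0.01}\le(\log n)^{-a}$ with probability tending to one.

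There are at most $n$ nodes and at most $n$ cells, and each costs $h^C$ operations. The least-squares problem is a Neumann Laplace equation on a square grid, which is solved by the fast cosine transform. This step and the final Fourier inversion cost $O(n\log n)$. The total is $O(n(\log n)^C)$, and the required photon level is $\lambda\ge h^{2A}$. ∎

### H. Proof of Theorem 2

**Part (a).** Let $I_t=|F(t)|^2$, a standard exponential variable. Compare the counts with independent Poisson$(\lambda)$ variables. The mutual information between $\xi$ and the data is then at most

$$m\lambda\,\mathbb E[I_t\log I_t-I_t+1]\le m\lambda\,\mathbb E(I_t-1)^2=m\lambda .$$

The event $\mathrm{NMSE}_n\le1/2$ requires squared cosine similarity at least $1/2$ with $\xi$ or $\xi^*$. For an estimate independent of $\xi$, this has probability at most $2\cdot2^{-(n-1)}$. The data processing inequality for relative entropy, applied to the indicator of this event, gives the claim.

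**Part (b).** Form $\xi'$ by shifting $\xi$ by one pixel, deleting the row that leaves the square, and filling the empty row with fresh Gaussians. Then $\xi'$ has the same law as $\xi$.

Up to a unimodular factor, $F_{\xi'}(t)$ differs from $F(t)$ by a complex Gaussian of variance $2/N$. So, with probability at least $1-1/m$, an adversary can present the exact magnitudes of $\xi'$ when the true image is $\xi$.

The inner products $\langle\xi,\xi'\rangle$ and $\langle\xi^*,\xi'\rangle$ have second moments $O(n)$. Hence the distance between $\xi$ and $\xi'$, modulo the trivial ambiguities, is $(\sqrt2+o(1))\sqrt n$ in probability. With probability $1-o(1)$, no output has $\mathrm{NMSE}_n\le1/4$ for both images. Either this adversary or the one that does nothing therefore causes failure with probability at least $1/2-o(1)$. ∎
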